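# Bubble trees without necks for harmonic maps into CAT(1) spaces in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Breiner and Lakzian proved the energy identity and the no-neck property for harmonic maps from a surface into a compact locally CAT(1) space. We prove both for domains of every dimension. They follow from an a priori estimate: the Jones numbers of the energy measure are summable over all scales, in an integrated sense, to every positive power. The results also hold for stationary harmonic maps into closed Riemannian manifolds.

## 1. Introduction

Throughout, $n\ge2$, $m=n-2$, and $X$ is a compact locally CAT(1) space. Fix $\tau_X\in(0,\frac12]$ such that closed balls of radius at most $\tau_X$ are convex and CAT(1). Energy means Korevaar–Schoen energy [KS].

As in [BL], a finite energy map is *harmonic* if each point has a neighbourhood which is mapped into a ball $B_\rho(P)$, $\rho<\tau_X$, and on which the map minimizes energy among maps into $\overline B_\rho(P)$ with the same trace. We call a map $u$ from a Riemannian $n$-manifold to $X$ **admissible** if either

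* **(A)** $u$ is harmonic, or
* **(B)** $X$ is a closed Riemannian manifold, scaled to have curvature at most $1$, and $u$ is a stationary harmonic map, possibly singular.

### Previous results

*Metric targets.* For $n=2$, Breiner and Lakzian [BL] proved the energy identity and the no-neck property in case (A). This extended the smooth theory of Sacks–Uhlenbeck, Jost and Parker [SU, J, P]. Meier, Vikman and Wenger [MVW] proved an energy identity for the infimal energy of homotopy classes in more general metric spaces, also for $n=2$.

*Smooth targets, $n\ge3$.* Lin [L] proved that the defect measure is rectifiable. Lin and Rivière [LR] proved the energy identity for spheres, and for any target under a uniform $W^{2,1}$ bound, which they conjectured. Naber and Valtorta [NV2] proved the energy identity for all closed targets. Two preprints of December 2026 [H1, H2] establish the $W^{2,1}$ bound for closed Riemannian targets and Euclidean domains.

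### Results

Write $\mathcal H^1_\infty(F)=\inf\{\sum_j\operatorname{diam}F_j: F\subset\bigcup_j F_j\}$. If $F$ is connected, then $\operatorname{diam}F\le \mathcal H^1_\infty(F)$.

**Theorem A.** *Let $M$ be a smooth Riemannian $n$-manifold without boundary, and let $u_k:M\to X$ be admissible maps with uniformly bounded energy. After passing to a subsequence, there are a map $u\in W^{1,2}(M,X)$, a closed countably $m$-rectifiable set $\Sigma$ of locally finite $\mathcal H^m$ measure, and a function $\theta>0$ on $\Sigma$ with the following properties. On $M\setminus\Sigma$, $u$ is harmonic and $u_k\to u$ locally uniformly. Moreover*
$$|\nabla u_k|^2\,d\mathrm{vol}\rightharpoonup|\nabla u|^2\,d\mathrm{vol}+\theta\,\mathcal H^m|_\Sigma .$$

*At $\mathcal H^m$-almost every $x\in\Sigma$, the map $u$ has a Lebesgue value $u(x)$, and the following holds along a further subsequence. Use normal coordinates $(y,z)\in\mathbb R^m\times\mathbb R^2$ at $x$ with $T_x\Sigma=\{z=0\}$. There are*

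* *discs $\mathbb D_k=\{y_k\}\times\overline B^2_{t_k}$ with $y_k\to0$ and $t_k\to0$,*
* *nonconstant harmonic maps $\omega_1,\dots,\omega_\ell:S^2=\mathbb R^2\cup\{\infty\}\to X$ and finite sets $S_i\subset\mathbb R^2$,*
* *points $x^i_k\in\mathbb D_k$ and scales $\lambda^i_k\to0$,*

*such that:*

1. **Bubbles.** *$u_k(x^i_k+\lambda^i_k(y,z))\to\omega_i(z)$ locally uniformly on $\mathbb R^m\times(\mathbb R^2\setminus S_i)$, and for $i\ne j$*
$$\frac{\lambda^i_k}{\lambda^j_k}+\frac{\lambda^j_k}{\lambda^i_k}+\frac{|x^i_k-x^j_k|}{\lambda^i_k+\lambda^j_k}\to\infty. \tag{1.1}$$

2. **Energy identity.** $\ \theta(x)=\lim_kE(u_k|_{\mathbb D_k})=\sum_iE(\omega_i)$.

3. **No necks.** *Put $K_i(R)=\{z:|z|\le R,\ \operatorname{dist}(z,S_i)\ge1/R\}$, and let*
$$N_k(R)=\mathbb D_k\setminus\bigcup_i\big(x^i_k+\lambda^i_k(\{0\}\times K_i(R))\big)$$
*be the neck region. Then*
$$\lim_{R\to\infty}\limsup_{k\to\infty}\mathcal H^1_\infty\big(u_k(N_k(R))\big)=0 .$$
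*Also $u_k(\partial\mathbb D_k)\to\{u(x)\}$ and $u_k(\mathbb D_k)\to\bigcup_i\omega_i(S^2)$ in the Hausdorff distance. In particular $\bigcup_i\omega_i(S^2)$ is connected and contains $u(x)$.*

For $n=2$, "almost every" means "every", and we recover the energy identity and no-neck property of [BL].

To state the underlying estimate, call a smooth metric $g$ on $B_4\subset\mathbb R^n$ *normalized* if $\|g-g_{\rm eucl}\|_{C^3}$ is below a small dimensional constant. After scaling, every point of $M$ has such a chart. In a chart, balls, planes and distances are Euclidean.

For an admissible map $u$ put $e=|\nabla u|^2$ and $\mu=e\,d\mathrm{vol}_g$. The *Jones numbers* of $\mu$ are given by
$$\beta(x,r)^2=\min_{L}\ r^{-n}\int_{B_r(x)}\operatorname{dist}(\cdot,L)^2\,d\mu ,$$
where $L$ runs over affine $m$-planes.

The *regularity scale* $r_u(x)$ is the supremum of those $r\le1$ for which $u$ is harmonic on $B_r(x)$ with $|\nabla u|\le1/r$ there. It is $0$ if there is no such $r$, and it is a $1$-Lipschitz function of $x$. Where $r_u>0$, put
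$$\gamma_u(x)=r_u(x)\operatorname*{ess\,sup}_{B_{r_u(x)/2}(x)}|\nabla u|\ \le1 .$$

**Theorem B.** *Let $g$ be normalized and let $u:(B_4,g)\to X$ be admissible with energy at most $\Lambda$. For every $p\in(0,1]$,*
$$\int_{B_1}\sum_{j\ge1}\beta(x,2^{-j})^p\,d\mu(x)+\int_{B_1}\frac{\gamma_u^{\,p}}{r_u^2}\,dx\le C(n,p,\Lambda,X).$$

The bound fails for $p=0$. For the standard bubble $(y,z)\mapsto z/\lambda\in S^2$ one has $r_u\le2(\lambda+|z|)$, so $\int r_u^{-2}\ge c\log(1/\lambda)$.

**Corollary C.** *Under the same hypotheses, the Lorentz quasinorms of $\nabla u$ on slices satisfy*
$$\int_{B^m_{1/2}}\|\nabla u(y,\cdot)\|^p_{L^{2,p}(B^2_{1/2})}\,dy\le C .$$
*In case (B), also $\int_{B_1}|\nabla^2u|^p\,r_u^{2p-2}\,dx\le C$.*

**What is new.** For smooth targets, the energy identity is due to [NV2], and the Hessian bound with $p=1$ is the estimate of [H1, H2]. To my knowledge the following are new:

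* the energy identity for CAT(1) targets when $n\ge3$;
* the no-neck property when $n\ge3$, even for general smooth targets;
* Theorem B for CAT(1) targets, and its range $p<1$ for smooth targets.

The range $p<1$ is what removes necks. The exponent $p=1$ bounds their length, while any smaller exponent forces that length to tend to zero. We do not use the results of [NV2, H1, H2].

**Method.** The main point is a dichotomy. Where $\mu$ is nearly flat, its Jones numbers either decay at a definite rate or grow at a definite rate on smaller scales. Both alternatives can be absorbed in a sum over scales.

The proof also uses several known ideas:

* Allard's harmonic approximation [A1];
* control of Jones numbers by the monotonicity formula [NV1];
* the splitting of energy into tangential, radial and angular parts [NV2];
* comparison with rotationally symmetric maps [SU];
* slicing [L, LR].

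## 2. Preliminaries

Constants $C,c>0$ depend only on $n,p,\Lambda,X$ unless stated otherwise. When $m=0$, $\mathbb R^m$ is a point of unit measure and all statements about $y$-derivatives are void.

### 2.1 Known facts

Let $u$ be as in Theorem B.

**(F1)** A Sobolev map into $X$ has a pullback tensor $\pi$. This is an integrable field of nonnegative symmetric forms with $e=\operatorname{tr}_g\pi$. The number $|\partial_Vu|=\pi(V,V)^{1/2}$ is the speed of $u$ along almost every line of direction $V$. Energy is lower semicontinuous under $L^2$ convergence, and the usual trace, Poincaré and compactness theorems hold [KS, B+].

**(F2) Stationarity.** For compactly supported vector fields $\xi$,
$$\int\langle eg-2\pi,\nabla\xi\rangle\,d\mathrm{vol}_g=0 .$$
In case (A) this follows from domain variations with small support and a partition of unity. In coordinates, with $T=(\operatorname{tr}\pi)I-2\pi$, it reads
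$$\int (T+S):\nabla\xi+S'\cdot\xi\,dx=0,\qquad |S|+|S'|\le C\|g-g_{\rm eucl}\|_{C^1}\,e. \tag{2.1}$$
It implies the standard monotonicity formula. Hence, for $x\in B_3$ and $r\le\frac12$,
$$\mu(B_r(x))\le Cr^m,\qquad \int_{B_{1/2}(x)}\frac{\pi_{x'}(x'-x,x'-x)}{|x'-x|^n}\,dx'\le C. \tag{2.2}$$
In particular $\beta\le C$.

**(F3)** Harmonic maps are locally Lipschitz [B+]. They satisfy
$$\tfrac12\Delta_g e\ge\langle \mathrm{Ric},\pi\rangle+|\pi|^2-e^2$$
weakly [FZ, Theorem 2]. The mean value inequality for subsolutions therefore gives
$$\operatorname*{ess\,sup}_{B_{s/2}(x')}e\le Cs^{-n}\mu(B_s(x'))\quad\text{whenever }B_s(x')\subset B_{r_u(x)}(x). \tag{2.3}$$

**(F4) $\varepsilon$-regularity.** There is $\varepsilon_0(n,X)>0$ such that, for $x\in B_3$ and $r\le 1$,
$$\mu(B_r(x))\le\varepsilon_0r^m\quad\Longrightarrow\quad r_u(x)\ge r/2 .$$

In case (B) this is Bethuel's theorem [Be], together with the classical fact that smooth harmonic maps minimize locally. In that case the set $\{r_u=0\}$ is $\mathcal H^m$-null.

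In case (A) that set is empty, and Schoen's argument [S] applies. Let $x_1$ nearly maximize $(\frac34r-|x_1-x|)^2e(x_1)$ on $B_{3r/4}(x)$. If this quantity is large, then $e\le8s^{-2}$ on $B_s(x_1)$, where $s=e(x_1)^{-1/2}$. The Bochner inequality and monotonicity then give $1\le Cs^{-m}\mu(B_s(x_1))\le C\varepsilon_0$, which is absurd. So $e\le Cr^{-2}$ on $B_{2r/3}(x)$. The mean value inequality now gives $e\le C\varepsilon_0r^{-2}$ on $B_{r/2}(x)$.

**(F5)** A finite energy harmonic map from a punctured $2$-disc into $X$ extends harmonically over the puncture [BL]. Nonconstant harmonic spheres have energy at least $\varepsilon_0(2,X)$, by (F4) applied to large discs.

### 2.2 Four lemmas

**Lemma 2.1.** *If $r_u(x)>0$, then $\gamma_u(x)\le C\beta(x,r_u(x))$.*

*Proof.* Rescale $B_{r_u(x)}(x)$ to $B_1$, and let $L$ be an optimal plane. Put $Q=\operatorname{ess\,sup}_{B_1}(1-|x'|)^{n+2}e(x')$, which is finite. Apply (2.3) with $s=(1-|x'|)/2$, and split $B_s(x')$ according to whether the distance to $L$ exceeds $ts$. The part near $L$ has volume at most $Ct^2s^n$, and $e\le Qs^{-n-2}$ on it. Hence $Q\le Ct^{-2}\beta^2+Ct^2Q$. Choose $t$ small. ∎

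Let $\mathcal B\subset X$ be a closed ball of radius at most $\tau_X$. The Euclidean cone $Y$ over $\mathcal B$ is CAT(0) [BH, II.3.14]. Identify $\mathcal B$ with the unit sphere of $Y$; this preserves speeds of curves.

For $P,Q\in\mathcal B$ put $D=d_Y(P,Q)\le d(P,Q)$. The point $(1-s)P+sQ\in Y$ has squared norm
$$N=1-s(1-s)D^2 .$$
Let $[P,Q]_s\in\mathcal B$ be its radial projection. Radial projection multiplies speeds by at most $N^{-1/2}$.

We use Reshetnyak's majorization theorem [R]. It says that a closed rectifiable curve in a CAT(0) space is the arclength-preserving image of the boundary of a convex plane region, under a $1$-Lipschitz map of that region. For a geodesic quadrilateral, the region can be taken to be a quadrilateral with the same side lengths.

**Lemma 2.2.** *Let $u,v$ be Sobolev maps into $\mathcal B$, let $D=d_Y(u,v)$, and let $s\in W^{1,2}$ take values in $[0,1]$. Almost everywhere, for every directional derivative $\partial$,*
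$$N^{1/2}\,|\partial[u,v]_s|\le(1-s)|\partial u|+s|\partial v|+D|\partial s|, \tag{2.4}$$
$$N\big(|\partial[u,v]_s|^2+|\partial[v,u]_s|^2\big)\le|\partial u|^2+|\partial v|^2+\tfrac12\Big(|\partial((1-2s)D)|^2-|\partial D|^2\Big). \tag{2.5}$$

*Proof.* Inequality (2.4) is convexity of the distance in $Y$.

For (2.5), as in [KS], majorize the quadrilateral formed by the values of $u$ and $v$ at two nearby points. Call the plane quadrilateral $P_0Q_0Q_1P_1$. Put $c_i=(P_i+Q_i)/2$, $w_i=Q_i-P_i$ and $\lambda_i=1-2s_i$. The interpolated points are $c_i\mp\lambda_iw_i/2$. Their squared displacements add up to
$$2|c_1-c_0|^2+\tfrac12|\lambda_1w_1-\lambda_0w_0|^2 .$$
With $D_i=|w_i|$ we have
$$|\lambda_1w_1-\lambda_0w_0|^2=(\lambda_1D_1-\lambda_0D_0)^2+\lambda_0\lambda_1\big(|w_1-w_0|^2-(D_1-D_0)^2\big).$$
The last bracket is nonnegative and $\lambda_0\lambda_1\le1$. Also $2|c_1-c_0|^2+\frac12|w_1-w_0|^2=|P_1-P_0|^2+|Q_1-Q_0|^2$. Pass to derivatives along almost every line, and project radially. ∎

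**Lemma 2.3.** *There is $\varepsilon_1\in(0,\tau_X)$ with the following property. Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain in a slab of width $t$, with a metric within a factor $2$ of the Euclidean one. Let $u$ be harmonic near $\overline\Omega$, with $t|\nabla u|\le\varepsilon_1$ and $u(\Omega)\subset\mathcal B=\overline B_{\varepsilon_1}(P)$. Then $u$ minimizes energy among maps $\Omega\to\mathcal B$ with the same trace.*

*Proof.* The direct method gives a minimizer $v$. For $\zeta\in C_c^\infty(\Omega)$, compare $v$ with $[v,P]_{\lambda\zeta^2}$ using (2.4), and let $\lambda\downarrow0$. This gives $\int\zeta^2e_v\le4\varepsilon_1\int|\zeta||\nabla\zeta||\nabla v|$. For $u$, use the gradient bound and the Poincaré inequality of the slab. Together these give
$$\int\zeta^2(e_u+e_v)\le C\varepsilon_1^2\int|\nabla\zeta|^2\qquad\text{for all }\zeta\in W^{1,2}_0(\Omega). \tag{2.6}$$

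Let $D=d_Y(u,v)\in W_0^{1,2}(\Omega)$. If $0\le\eta\in W^{1,2}\cap L^\infty$ has small compact support and $\lambda>0$ is small, then $[u,v]_{\lambda\eta}$ and $[v,u]_{\lambda\eta}$ are competitors for $u$ and $v$. Letting $\lambda\downarrow0$ in (2.5) gives
$$2\int\nabla D\cdot\nabla(\eta D)\le\int\eta D^2(e_u+e_v).$$
A partition of unity removes the restriction on the size of the support.

Take $\eta=\psi/(D+\delta)$ with $0\le\psi\in C^\infty_c(\Omega)$, and let $\delta\downarrow0$. By (2.6),
$$2\int\nabla D\cdot\nabla\psi\le\int\psi D(e_u+e_v)\le C\varepsilon_1^2\|\nabla\psi\|_2\|\nabla D\|_2 .$$
Letting $\psi\to D$ shows that $D=0$ if $\varepsilon_1$ is small. ∎

**Lemma 2.4.**

*(i) Let $u_k$ be harmonic for metrics $g_k\to g$, locally uniformly Lipschitz, and locally uniformly convergent to $u$. Then $u$ is harmonic and the energy measures converge weakly.*

*(ii) If $(y,z)\mapsto\omega(z)$ is harmonic on Euclidean $\mathbb R^m\times U$, then $\omega$ is harmonic on $U$.*

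*Proof.* (i) On a small ball $B$, Lemma 2.3 applies to all $u_k$ with $k$ large, with one target ball $\mathcal B$. Let $B'\Subset B$ be a ball, and let $v:B\to\mathcal B$ equal $u$ outside $B'$. Compare $u_k$ with $[v,u_k]_s$, where $s=0$ on $B'$, $s=1$ outside the $t$-neighbourhood of $B'$, and $|\nabla s|\le C/t$. By (2.4),
$$\limsup_k E(u_k,B')\le E(v,B')+O(t).$$
Let $t\to0$. By lower semicontinuity, $u$ minimizes on $B'$. The choice $v=u$ gives convergence of the energies.

(ii) For a small disc $B\Subset U$, Lemma 2.3 applies on $B^m_R\times B$ for every $R$. Given a competitor $v$ on $B$, compare with $[\omega,v]_{s(y)}$, where $s(y)=\min(1,R-|y|)$. Divide by $R^m$ and let $R\to\infty$. ∎

## 3. Decay or growth

Write $x=(y,z)$, $z=\rho e^{i\vartheta}$, $L=\{z=0\}$ and $Z_R=B^m_R\times B^2_1$. Indices $i,j$ refer to $y$, and indices $a,b$ refer to $z$. Split
$$\operatorname{tr}\pi=e^{\rm tan}+e^{\rm rad}+e^{\rm ang},$$
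where
$$e^{\rm tan}=\sum_i\pi_{ii},\qquad e^{\rm rad}=|\partial_\rho u|^2,\qquad e^{\rm ang}=\rho^{-2}|\partial_\vartheta u|^2 .$$
Note that $\sum_aT_{aa}=2e^{\rm tan}$ and $T_{ia}=-2\pi_{ia}$.

**Proposition 3.1.** *Let $u_k$ be admissible on $(B_{20},g_k)$, and let $0<\varepsilon_k\to0$. Assume that*
$$\|g_k-g_{\rm eucl}\|_{C^3}=o(\varepsilon_k^2),\quad \mu_k(B_{20})\le C,\quad\mu_k(B_3)\ge c,\quad\int_{B_{20}}|z|^2d\mu_k\le\varepsilon_k^2 .$$
*Assume also that, for some $A<\infty$ and all $s=\frac12,\frac14,\dots$,*
$$\limsup_k\ \varepsilon_k^{-p}\int_{Z_{10}}\beta_k(x,s)^p\,d\mu_k\le As^{-p/2}. \tag{3.1}$$
*Then for $0<t<\frac18$,*
$$\limsup_k\ \varepsilon_k^{-2}\int_{B_3}\beta_k(x,t)^2\,d\mu_k\le C_*t^{1/2},$$
*where $C_*$ is independent of $A$ and $t$.*

*Proof.* We pass to subsequences freely. No constant $C$ below depends on $A$. By (2.1),
$$\int T_k:\nabla\xi\,dx=o(\varepsilon_k^2)\,\|\xi\|_{C^1}. \tag{3.2}$$
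The measures $\mu_k$ and $\operatorname{tr}\pi_k\,dx$ agree up to a factor $1+o(\varepsilon_k^2)$.

**Step 1: limits.** Take $\xi=\varphi(y)^2\chi_0(z)z$, where $\varphi$ and $\chi_0$ are cutoffs equal to $1$ on $B^m_{12}$ and $B^2_1$. Then
$$T:\nabla\xi=2\varphi^2\chi_0e^{\rm tan}+\varphi^2T(\nabla\chi_0,z)-4\varphi\chi_0\pi(\nabla\varphi,z).$$
By (3.2) and Cauchy–Schwarz,
$$\int_{Z_{12}}e_k^{\rm tan}\le C\varepsilon_k^2. \tag{3.3}$$

On compact subsets of $Z_{12}\setminus L$, (F4) and (2.3) show that for large $k$ the map $u_k$ is harmonic, with $e_k\le C\varepsilon_k^2\rho^{-n-2}$. So $\varepsilon_k^{-2}\pi_k\to\hat\pi$ weakly-$*$ in $L^\infty_{\rm loc}(Z_{12}\setminus L)$. With $\hat e=\operatorname{tr}\hat\pi$,
$$\hat e\le C\rho^{-n-2},\qquad\int_{Z_{12}}\big(\rho^2\hat e+\hat e^{\rm tan}\big)\,dx\le C. \tag{3.4}$$

From now on $\chi(z)$ is a radial cutoff, supported in $B^2_1$ and equal to $1$ on $B^2_{1/2}$.

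The weak limit of $\pi_k\,dx$ on $Z_{12}$ is carried by $L$, and by (3.3) it has only $zz$-components. Test (3.2) with $\varphi(y)\chi z_a\partial_b$ and with $\varphi(y)\chi\partial_i$. This gives
$$\mu_k\rightharpoonup\theta\,\mathcal H^m|_L,\qquad(\pi_k)_{ab}\,dx\rightharpoonup\tfrac\theta2\delta_{ab}\,\mathcal H^m|_L, \tag{3.5}$$
where $\theta$ is constant. The mass bounds give $c\le\theta\le C$.

**Step 2: the centre of mass is harmonic.** By Cauchy–Schwarz, the measures $\varepsilon_k^{-1}z\,\mu_k$ and $\varepsilon_k^{-1}(\pi_k)_{ia}dx$ have bounded mass, and their limits are carried by $L$. The first limit has the form $\theta h(y)\,dy$ with $\theta\int|h|^2\le1$. Call the second limit $q_{ia}$.

Test (3.2) with $\varphi\chi z_a\partial_i$ and with $\varphi\chi\partial_a$, and divide by $\varepsilon_k$. We obtain
$$q_{ia}=-\tfrac\theta2\partial_ih_a,\qquad\sum_i\partial_iq_{ia}=0. \tag{3.6}$$
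Thus $h$ is harmonic, and $\|h\|_{C^2(B^m_{11})}\le C$.

Define nonnegative measures $V$ and $\tau$ on $L\cap Z_{11}$ by
$$\varepsilon_k^{-2}|z-\varepsilon_kh(y)|^2\mu_k\rightharpoonup V+\rho^2\hat e\,dx,\qquad\varepsilon_k^{-2}e_k^{\rm tan}dx\rightharpoonup\tau+\hat e^{\rm tan}dx .$$
Evaluate $\pi_k\ge0$ on the vectors $\partial_i+\varepsilon_k\sum_a(\partial_ih_a)\partial_a$ and sum over $i$. Divide by $\varepsilon_k^2$, pass to the limit, and restrict to $L$. By (3.5) and (3.6) the result is $\tau-\theta|\nabla h|^2dy+\frac\theta2|\nabla h|^2dy\ge0$. That is,
$$2\tau\ge\theta|\nabla h|^2dy. \tag{3.7}$$

**Step 3: $V$ is absolutely continuous.** We may assume $m\ge1$. Put $\Psi=\chi|z|^2$, and let $W$ be the weak limit of the projections of $\varepsilon_k^{-2}\Psi\mu_k$ to $B^m_{12}$. Since $V\le2W+2\theta|h|^2dy$, it suffices to treat $W$.

For $\xi=\Psi\nabla_y\varphi-\varphi\nabla_z\Psi$ the mixed terms cancel:
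$$T:\nabla\xi=\Psi\,T_{yy}:\nabla^2\varphi-\varphi\,T_{zz}:\nabla^2\Psi .$$
Since $\nabla_z^2\Psi=2I$ near $L$, we have $|T_{zz}:\nabla^2\Psi|\le C(e^{\rm tan}+\rho^2e)$. Divide (3.2) by $\varepsilon_k^2$ and pass to the limit. This gives
$$\Delta W=2\operatorname{div}\operatorname{div}F+\lambda,\qquad F(y)=\int\Psi\,\hat\pi_{yy}\,dz,$$
where $\lambda$ is a finite signed measure. There is no contribution to $F$ from $L$, because of (3.3) and because $\Psi$ vanishes on $L$.

Let $F_t$ be the contribution of $\{t<\rho<2t\}$ to $F$. By (3.4),
$$\|F_t\|_1\le Ct^2,\qquad\|F_t\|_\infty\le Ct^{2-n}.$$
Hence $\|F_t\|_{n/(n-1)}\le Ct$. Summing over dyadic $t$ gives $F\in L^{n/(n-1)}$.

Locally, $W$ is therefore the sum of a Calderón–Zygmund transform of $F$, the Newtonian potential of a finite measure, and a harmonic function. So $W\in L^1_{\rm loc}$. We write $V$ also for the density of $V$.

**Step 4: $V=0$ on $B^m_9$.** This is the only step that uses (3.1). Fix a dyadic $s\le\frac12$. Let $I$ run over the cubes of diameter $s/4$ of a grid in $\mathbb R^m$ that meet $B^m_9$. Let $B_I\subset\mathbb R^n$ be the ball of radius $s/2$ about the centre of $I\times\{0\}$. We claim that
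$$\liminf_k\ \varepsilon_k^{-2}\min_{L'}\int_{B_I}\operatorname{dist}(\cdot,L')^2d\mu_k\ge V(I). \tag{3.8}$$

The minimum is at most $\varepsilon_k^2$, so by (3.5) the optimal planes converge to $L$. They are therefore graphs of affine maps $\varepsilon_kl_k(y)$, and the distance to them is $(1+o(1))|z-\varepsilon_kl_k(y)|$. It follows that $\int_{B_I}|l_k|^2d\mu_k\le C$. By (3.5), the $l_k$ form a bounded sequence of affine maps.

Take $\zeta\in C_c(B_I)$ with $0\le\zeta\le1$ and $\zeta=1$ on $I\times\{0\}$. Then
$$\int\zeta\Big|\frac z{\varepsilon_k}-l_k\Big|^2d\mu_k\ge\int\zeta\Big|\frac z{\varepsilon_k}-h\Big|^2d\mu_k+2\int\zeta\Big(\frac z{\varepsilon_k}-h\Big)\cdot(h-l_k)\,d\mu_k .$$
The last integral tends to $0$ by the definition of $h$. This proves (3.8).

For $x\in I\times B^2_{s/4}$ we have $B_I\subset B_s(x)$. So (3.1), (3.5) and (3.8) give
$$\sum_I\theta|I|\,\big(s^{-n}V(I)\big)^{p/2}\le As^{-p/2}.$$
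Since $|I|$ is comparable to $s^{n-2}$, Jensen's inequality yields
$$\int_{B^m_9}V^{p/2}dy\le CAs^{p/2}.$$
Let $s\to0$.

**Step 5: the angular energy.** We prove
$$\int_{B^m_9\times\{t<\rho<2t\}}\hat e^{\rm ang}\le Ct^2\qquad(0<t\le\tfrac14). \tag{3.9}$$

Fix a domain $\Omega=B^m_{11}\times\{t_1<\rho<t_2\}$ with $0<t_1<t_2<1$. On $\Omega$, both $|\nabla u_k|$ and the diameter of the image are $O(\varepsilon_k)$. So Lemma 2.3 applies for large $k$. Put
$$D_k(y,\rho,\vartheta,\alpha)=d_Y\big(u_k(y,\rho e^{i\vartheta}),u_k(y,\rho e^{i\alpha})\big),\qquad w_k=\varepsilon_k^{-1}\Big(\operatorname*{avg}_{\vartheta,\alpha}D_k^2\Big)^{1/2} .$$
The functions $w_k(y,\rho)$ are locally uniformly bounded and Lipschitz. They converge locally uniformly on $Z_{11}\setminus L$ to a function $w\ge0$.

Reshetnyak majorization and the planar Wirtinger inequality give $\varepsilon_k^2w_k^2\le2\rho^2\operatorname{avg}_\vartheta e_k^{\rm ang}$. Hence
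$$w^2\le2\rho^2\operatorname*{avg}_\vartheta\hat e^{\rm ang},\qquad\int_{Z_{11}}w^2\le C. \tag{3.10}$$

Let $s=s(y,\rho)\in C^\infty_c(\Omega)$ with $0\le s\le\frac12$. For each $\alpha$, compare $u_k$ with the map
$$(y,\rho e^{i\vartheta})\mapsto\big[u_k(y,\rho e^{i\vartheta}),\,u_k(y,\rho e^{i\alpha})\big]_s ,$$
and average over $\alpha$. Replacing $N$ by $1$ and $g_k$ by the Euclidean metric costs $o(\varepsilon_k^2)$. Up to this error we have two bounds.

* By (2.4), the angular energy density of the competitor is at most $(1-s)^2e_k^{\rm ang}$.
* Let $\partial$ be $\partial_i$ or $\partial_\rho$. Exchanging $\vartheta$ and $\alpha$ exchanges the two terms on the left of (2.5). So the average over $(\vartheta,\alpha)$ of the $\partial$-energy density increases by at most the average of
$$-s(1-s)|\partial D_k|^2-(1-2s)D_k\,\partial D_k\,\partial s+D_k^2|\partial s|^2 .$$

By Cauchy–Schwarz, $\operatorname{avg}|\partial D_k|^2\ge\varepsilon_k^2|\partial w_k|^2$. Minimality of $u_k$ and weak lower semicontinuity now give
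$$\int s(2-s)\hat e^{\rm ang}+s(1-s)|\nabla w|^2+(1-2s)w\nabla w\cdot\nabla s\le\int w^2|\nabla s|^2 .$$
Put $s=\lambda\eta$, divide by $\lambda$, and let $\lambda\downarrow0$:
$$\int\nabla w\cdot\nabla(\eta w)+2\eta\,\hat e^{\rm ang}\le0. \tag{3.11}$$
By approximation, this holds for all rotation-invariant Lipschitz $\eta\ge0$ with compact support in $Z_{11}\setminus L$.

Insert (3.10), take $\eta=\psi/(w+\delta)$ with $\psi\ge0$ a rotation-invariant test function, and let $\delta\downarrow0$. We get $\Delta w\ge w/\rho^2$ weakly off $L$. Equivalently,
$$f(y,z')=w(y,|z'|)/|z'|$$
is subharmonic on $B^m_{11}\times(B^4_1\setminus\{0\})$. By (3.10), $\|f\|_{L^2}\le C$.

The set $\{z'=0\}$ is removable for $f$. Indeed, cutting off a test function at $|z'|\sim\delta$ produces an error
$$O\Big(\delta^{-2}\int_{|z'|<2\delta}f\Big)=O\big(\|f\|_{L^2(|z'|<2\delta)}\big)\to0 .$$
The mean value inequality therefore gives $w\le C\rho$ on $B^m_{10}\times B^2_{3/4}$.

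Finally, (3.11) implies $4\int\eta\,\hat e^{\rm ang}\le\int w^2\Delta\eta$ for smooth $\eta$. A cutoff supported in $B^m_{10}\times\{t/2<\rho<3t\}$, with $|\Delta\eta|\le Ct^{-2}$, gives (3.9).

**Step 6: the radial and tangential energy.** Let $0\le\varphi\in C_c^\infty(B^m_9)$. Let $\psi(\rho)\ge0$ be smooth, constant near $0$, and compactly supported in $[0,1)$. For $\xi=\varphi\psi\,(z-\varepsilon_kh(y))$,
$$T_k:\nabla\xi=2\varphi\psi e_k^{\rm tan}+\varphi\psi'\,T_k\Big(\frac z\rho,z-\varepsilon_kh\Big)-2\psi\,\pi_k(\nabla\varphi,z-\varepsilon_kh)+2\varepsilon_k\varphi\psi\sum_{i,a}(\pi_k)_{ia}\partial_ih_a .$$
Integrate, divide by $\varepsilon_k^2$, and let $k\to\infty$. The contributions of $L$ are as follows.

* The first and last terms contribute $\psi(0)\int\varphi\,(2\,d\tau-\theta|\nabla h|^2dy)$. This is nonnegative by (3.7).
* The second term vanishes near $L$.
* The third term contributes nothing. By Cauchy–Schwarz, (3.3) and Step 4, its part over $\{\rho\le t\}$ is in the limit at most $C_{\varphi,\psi}(\int_{\rho\le t}\rho^2\hat e)^{1/2}$. This tends to $0$ with $t$.

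Therefore
$$\int\varphi\Big[(2\psi+\rho\psi')\hat e^{\rm tan}+\rho\psi'(\hat e^{\rm ang}-\hat e^{\rm rad})\Big]\le2\int\psi|\nabla\varphi|\,\rho\,(\hat e^{\rm tan}\hat e)^{1/2}. \tag{3.12}$$
By approximation, $\psi$ may be taken Lipschitz. We apply (3.12) twice.

First take $\varphi=1$ on $B^m_8$. Let $\psi$ equal $1$ on $[0,t]$ and decrease linearly to $0$ at $2t$, where $t\le\frac14$. By (3.4) and (3.9),
$$\int_{B^m_8\times\{t<\rho<2t\}}\hat e\le C .$$
Summing over dyadic $t$ gives $\int_{Z_8}\rho^{1/2}\hat e\le C$.

Next take $\varphi$ supported in $B^m_8$ and equal to $1$ on $B^m_7$, and take $\psi=\chi\cdot\max(\rho,t)^{-1/2}$. The right side of (3.12) is at most $C$ by the bound just proved. The bracket on the left is nonnegative for $\rho<t$. For $t<\rho<\frac12$ it equals
$$\tfrac12\rho^{-1/2}\big(3\hat e^{\rm tan}+\hat e^{\rm rad}-\hat e^{\rm ang}\big).$$
The region $\rho\ge\frac12$ is controlled by (3.4). Using (3.9) and letting $t\to0$, we conclude that
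$$\int_{Z_7}\rho^{-1/2}\hat e\le C. \tag{3.13}$$

**Step 7: conclusion.** For $x\in B_3$ we have $\beta_k(x,t)^2\le t^{-n}\varepsilon_k^2$. Since $\mu_k(\{\rho\ge t\})\to0$, points with $\rho\ge t$ contribute nothing in the limit.

For the other points $x=(y,z)$, use the tangent plane to the graph of $\varepsilon_kh$ over $y$:
$$\beta_k(x,t)^2\le2t^{-n}\int_{B_t(x)}|z'-\varepsilon_kh(y')|^2d\mu_k(y',z')+C\varepsilon_k^2t^2 .$$
Integrate in $x$. By Fubini, (2.2), Step 4 and (3.13),
$$\limsup_k\varepsilon_k^{-2}\int_{B_3}\beta_k(x,t)^2d\mu_k\le Ct^{-2}\int_{Z_7\cap\{\rho\le2t\}}\rho^2\hat e+Ct^2\le Ct^{1/2}.\qquad∎$$

## 4. Proof of Theorem B

**Lemma 4.1.** *There is $C_0$ such that for all $\sigma\in(0,\frac1{16})$ and $\eta\in(0,1)$ there is $\delta>0$ with the following property. Let $u$ be as in Theorem B, let $x_0\in B_2$, and suppose that*
$$\mu(B_r(x_0))\ge\varepsilon_0(r/2)^m,\qquad \varepsilon:=\beta(x_0,32r)+r^{1/4}\le\delta .$$
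*Then*
$$\int_{B_r(x_0)}\beta(x,\sigma r)^pd\mu\le C_0\sigma^{p/4}\varepsilon^pr^m+\eta\sum_{i\ge0}2^{-ip/2}\int_{B_{32r}(x_0)}\beta(x,2^{-i}r)^pd\mu. \tag{4.1}$$

*Proof.* Suppose (4.1) fails along a sequence of maps, metrics and balls with $\varepsilon\to0$. The left side is at most $C_\sigma\varepsilon^pr^m$. So for every $i$,
$$\int_{B_{32r}(x_0)}\beta(x,2^{-i}r)^pd\mu\le\eta^{-1}C_\sigma2^{ip/2}\varepsilon^pr^m. \tag{4.2}$$

By the lower mass bound, an optimal plane for $\beta(x_0,32r)$ eventually contains a point $x_1\in B_{1.1r}(x_0)$. Choose affine coordinates centred at $x_1$, orthonormal for $r^{-2}g(x_0)$, in which this plane is $\{z=0\}$. Since $g$ is normalized, the change of coordinates is a dilation composed with a $1.01$-bi-Lipschitz map.

In the new coordinates, $B_r(x_0)$ lies in $B_3$, and $B_{20}$ lies in $B_{32r}(x_0)$. The metric $r^{-2}g$ is Euclidean up to $O(r)=O(\varepsilon^4)$ in $C^3$. The new Jones numbers $\tilde\beta$ satisfy
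$$\tilde\beta(\cdot,s)\le C\beta(\cdot,2sr),\qquad\beta(\cdot,\sigma r)\le C\tilde\beta(\cdot,2\sigma).$$

So Proposition 3.1 applies with $\varepsilon_k=C\varepsilon$, and (4.2) supplies (3.1). Take $t=2\sigma$ and use Hölder's inequality. The left side of (4.1) is then eventually at most $C\sigma^{p/4}\varepsilon^pr^m$, with $C$ independent of $\sigma$ and $\eta$. This is a contradiction if $C_0>C$. ∎

**Lemma 4.2.** *For every $\delta>0$,*
$$\sum_{j\ge1}\mu\{x\in B_2:\beta(x,2^{-j})>\delta\}\le C_\delta .$$

*Proof.* Put $Q(x',x'')=\pi_{x''}(x''-x',x''-x')$. We claim that there is $c_\delta>0$ such that $r\le c_\delta$ and $\beta(x,r)>\delta$ imply
$$\int_{B_{2r}(x)}\int_{B_{2r}(x)}Q\,dx''\,d\mu(x')\ge c_\delta r^{2m+2}. \tag{4.3}$$

If not, rescale a sequence of counterexamples and take a weak limit of $\pi\,dx$. After a linear change of coordinates the limit metric is Euclidean. The limit has the form $\Pi\,\nu$, where $\nu$ is a measure on an open ellipsoid, $\Pi\ge0$, and $\operatorname{tr}\Pi=1$. It has three properties:

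* $\operatorname{div}((I-2\Pi)\nu)=0$;
* $\operatorname{spt}\nu$ lies in no $m$-plane;
* $\Pi(x'')(x''-x')=0$ for $\nu$-almost every $x''$ and all $x'\in\operatorname{spt}\nu$.

So $\Pi$ annihilates all directions of the affine hull of $\operatorname{spt}\nu$. Since $\Pi\ne0$, that hull is a hyperplane, and $\Pi=\mathbf n\otimes\mathbf n$ for its unit normal $\mathbf n$. The matrix $I-2\Pi$ is then constant and invertible, so $\nabla\nu=0$. A nonzero constant measure cannot be carried by a hyperplane. This proves (4.3).

Integrate (4.3) in $x$ with respect to $\mu$. By Fubini and the first bound in (2.2),
$$\mu\{x\in B_2:\beta(x,r)>\delta\}\le C_\delta\,r^{-n}\int_{B_3}\int_{B_{4r}(x')}Q\,dx''d\mu(x').$$
Sum over small dyadic $r$ and use the second bound in (2.2). The finitely many remaining scales contribute at most $C_\delta$. ∎

**Proof of Theorem B.** Let $\zeta$ be a Lipschitz cutoff, equal to $1$ on $B_{5/4}$ and supported in $B_{3/2}$. Put
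$$b_j=\int\zeta\,\beta(x,2^{-j})^pd\mu\le C .$$
Let $\sigma=2^{-j_0}$ and $\eta$ be constants to be chosen, and let $\delta$ be given by Lemma 4.1. Consider $r=2^{-j}$ with $j\ge j_1$, where $j_1\ge 10$ is so large that $r^{1/4}\le\delta/2$.

Call $x\in B_{3/2}$ *good at scale $r$* if
$$\mu(B_{r/2}(x))>\varepsilon_0(r/2)^m\quad\text{and}\quad\beta(x,64r)\le2^{-n}\delta .$$
If $x$ is good, then every $x_0\in B_{r/2}(x)$ satisfies the hypotheses of Lemma 4.1.

Multiply (4.1) by $r^{-m}\zeta(x_0)$, and integrate with respect to $\mu$ over all $x_0$ satisfying those hypotheses. Apply Fubini. On the left use the lower mass bound at good points, and on the right use (2.2). Replacing $\zeta(x_0)$ by $\zeta(x)$ costs $O(r)$. We obtain
$$\int_{\rm good}\zeta\,\beta(x,\sigma r)^pd\mu\le C_1\sigma^{p/4}b_{j-5}+C_1\eta\sum_{i\ge0}2^{-ip/2}b_{j+i}+Cr^{p/4},$$
with $C_1$ independent of $\sigma$ and $\eta$. Now fix $\sigma$ and $\eta$ so that
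$$C_1\sigma^{p/4}\le\tfrac14,\qquad C_1\eta\sum_{i\ge0}2^{-ip/2}\le\tfrac14 .$$

The points that are not good make a bounded contribution to $\sum_jb_{j+j_0}$. For those failing the second condition, this is Lemma 4.2. If $x$ fails the first condition, then $r\le4r_u(x)$ by (F4), and so $\beta(x,\sigma r)\le Cr/r_u(x)$. For fixed $x$, the sum of $(r/r_u(x))^p$ over dyadic $r\le4r_u(x)$ is at most $C$.

Let $S_J=\sum_{j\le J}b_j$. Since $b_j\le C$, we have $S_{J+i}\le S_J+Ci$. Summing over $j_1\le j\le J$ gives
$$S_J\le\tfrac14S_J+C_1\eta\sum_{i\ge0}2^{-ip/2}(S_J+Ci)+C\le\tfrac12S_J+C .$$
Hence
$$\int_{B_{5/4}}\sum_{j\ge1}\beta(x,2^{-j})^pd\mu\le C. \tag{4.4}$$

For the second integral in Theorem B, let $x\in B_1$ with $0<r=r_u(x)\le\frac1{20}$. Choose $j$ with $5r\le2^{-j}<10r$. By (F4), $\mu(B_{4r}(x))>\varepsilon_0(4r)^m$. By Lemma 2.1, $\gamma_u(x)\le C\beta(x',2^{-j})$ for all $x'\in B_{4r}(x)$. So
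$$\frac{\gamma_u(x)^p}{r_u(x)^2}\le C2^{jn}\int_{B_{5/4}\cap B_{2^{-j}}(x)}\beta(x',2^{-j})^pd\mu(x').$$
Bound the right side by its sum over all $j$, integrate in $x$, and use (4.4). The set $\{r_u>\frac1{20}\}$ contributes at most $C$, and $\{r_u=0\}$ is a null set. ∎

**A covering of slices.** Let $|y|<\frac12$, and suppose that $r_u>0$ on $\{y\}\times\overline B^2_{3/4}$. Let $F\subset\overline B^2_{1/2}$. By Vitali's lemma there are points $z_j\in F$, with $\rho_j=r_u(y,z_j)$, such that the discs $B^2_{\rho_j/50}(z_j)$ are disjoint and the discs $B^2_{\rho_j/10}(z_j)$ cover $F$. Put
$$\alpha_j=\rho_j\operatorname*{ess\,sup}_{B_{\rho_j/5}(y,z_j)}|\nabla u|\le\gamma_u(y,z_j).$$
Since $r_u$ is $1$-Lipschitz, on $B^2_{\rho_j/50}(z_j)$ we have $\alpha_j\le2\gamma_u(y,\cdot)$ and $r_u(y,\cdot)\le2\rho_j$. Thus
$$\sum_j\alpha_j^p\le C\int_{B^2_{3/4}}\frac{\gamma_u^p}{r_u^2}(y,z)\,dz. \tag{4.5}$$

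**Proof of Corollary C.** For almost every $y$, take $F=B^2_{1/2}$. The function $s\mapsto s^{p/2}$ is subadditive, so
$$\int_0^\infty t^{p-1}\big|\{z\in F:|\nabla u|(y,z)>t\}\big|^{p/2}dt\le C\sum_j\rho_j^p\int_0^{\alpha_j/\rho_j}t^{p-1}dt\le C\sum_j\alpha_j^p .$$
Integrate in $y$, and use (4.5) and Theorem B. In case (B), interior elliptic estimates give $|\nabla^2u|\le C\gamma_u/r_u^2$, so the second claim also follows from Theorem B. ∎

## 5. Proof of Theorem A

**Step 1: the concentration set.** Work in normalized charts. Pass to a subsequence such that $\mu_k\rightharpoonup\mu_\infty$ and $r_{u_k}\to r_\infty$ locally uniformly. There are two cases at each point $x$.

* If $r_\infty(x)=0$, then (F4) gives $\mu_\infty(\overline B_s(x))\ge\varepsilon_0s^m$ for all small $s$.
* If $r_\infty(x)>0$, then near $x$ the maps are harmonic and uniformly Lipschitz, so Lemma 2.4 applies to a subsequence.

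Thus $\Sigma=\{r_\infty=0\}$ is closed, and it is exactly the set where $\mu_\infty$ has positive $m$-density. By (2.2), $\mu_\infty|_\Sigma$ is locally comparable to $\mathcal H^m|_\Sigma$.

Off $\Sigma$, a subsequence converges locally uniformly to a harmonic map $u$, and $\mu_\infty=|\nabla u|^2d\mathrm{vol}$ there. By lower semicontinuity, $u\in W^{1,2}(M,X)$.

By monotonicity, the $m$-density of $\mu_\infty$ with respect to geodesic balls exists everywhere. The $m$-density of $|\nabla u|^2d\mathrm{vol}$ vanishes $\mathcal H^m$-almost everywhere. Preiss's theorem [Pr] says that a Radon measure whose $m$-density exists and is positive and finite almost everywhere is $m$-rectifiable. Applied after an isometric embedding of $M$, it gives $\mu_\infty|_\Sigma=\theta\mathcal H^m|_\Sigma$ with $\Sigma$ rectifiable. At almost every $x\in\Sigma$, the blow-ups of $\mu_\infty$ converge to $\theta(x)\mathcal H^m|_{T_x\Sigma}$.

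**Step 2: Lebesgue values.** Off $\Sigma$, convergence of the energy measures gives $\liminf_k\gamma_{u_k}/r_{u_k}\ge|\nabla u|$ almost everywhere. By Theorem B with $p=1$ and Fatou's lemma,
$$\int_{B_1}|\nabla u|/r_\infty\le C .$$
For $x\in\Sigma$ we have $|x-x'|\ge r_\infty(x')$. So (2.2) gives
$$\int_{\Sigma\cap B_{1/2}}|x-x'|^{1-n}d\mu_\infty(x)\le C/r_\infty(x').$$
By Fubini, $\int_{B_1}|\nabla u|(x')|x-x'|^{1-n}dx'$ is finite for $\mathcal H^m$-almost every $x\in\Sigma\cap B_{1/2}$.

At such a point, the Poincaré inequality shows that the mean oscillations of $u$ on the balls $B_{2^{-j}}(x)$ are summable. Hence $u$ has a Lebesgue value $u(x)$.

**Step 3: choice of discs.** Fix a point $x$ with the properties found in Steps 1 and 2, and write $\theta=\theta(x)$. Constants may now depend on $\theta$. Let $R_k\to0$ so slowly that the maps $v_k=u_k(\exp_x(R_k\,\cdot))$ satisfy
$$\mu_{v_k}\rightharpoonup\theta\,\mathcal H^m|_L,\qquad d(v_k,u(x))\to0\text{ in }L^1_{\rm loc}.$$
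From now on $e_k$ and $\pi_k$ refer to $v_k$.

By (F4) and (2.3), $e_k\to0$ and $v_k\to u(x)$ locally uniformly off $L$. The computation leading to (3.3) gives $\int_{Z_2}e_k^{\rm tan}\to0$.

Let $\mathbb D=\overline B^2_{1/2}$. We claim that $\int_{\mathbb D}e_k(y,z)\,dz\to\theta$ in measure on $B^m_1$. This is a form of Allard's constancy lemma [A2], used similarly in [L]. It suffices to treat $f_k(y)=\int\chi\operatorname{tr}\pi_k\,dz$, with $\chi$ as in Section 3.

Testing (2.1) with $\varphi(y)\chi(z)\partial_i$ gives $\nabla f_k=\operatorname{div}A_k+A_k'$, where $A_k,A'_k\to0$ in $L^1(B^m_2)$. For a cutoff $\zeta(y)$ it follows that
$$\zeta f_k=\Delta^{-1}\operatorname{div}\operatorname{div}(\zeta A_k)+\Delta^{-1}\operatorname{div}G_k ,$$
where the $G_k$ are bounded in $L^1$ and have a common compact support. The first term tends to $0$ in distributions, and also in measure by the weak $L^1$ Calderón–Zygmund estimate. The second term is precompact in $L^1_{\rm loc}$. Since $f_k\to\theta$ in distributions, the claim follows.

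We now choose points $y'_k\in B^m_{1/2}$, and write $\varrho_k(z)=r_{v_k}(y'_k,z)$ and $\gamma_k(z)=\gamma_{v_k}(y'_k,z)$. Use the maximal inequality, Theorem B with $p=\frac12$ together with Chebyshev's inequality, and the claim. They let us arrange, respectively,
$$\sup_{0<r<1}r^{-m}\int_{B^m_r(y'_k)\times B^2_1}e_k^{\rm tan}+\int_{\mathbb D}e_k^{\rm tan}(y'_k,z)\,dz\to0, \tag{5.1}$$
$$\int_{B^2_{3/4}}\gamma_k^{1/2}\varrho_k^{-2}\,dz\le C, \tag{5.2}$$
$$\int_{\mathbb D}e_k(y'_k,z)\,dz\to\theta. \tag{5.3}$$
By avoiding null sets of $y$, we also arrange that:

* $\varrho_k>0$ on $\overline B^2_{3/4}$;
* almost every point of the slice is a Lebesgue point of $e_k$;
* the pullback tensor of $v_k(y'_k,\cdot)$ is the $zz$-block of $\pi_k$.

Put $\mathbb D_k=R_k(\{y'_k\}\times\mathbb D)$. Then $E(u_k|_{\mathbb D_k})\to\theta$ and $u_k(\partial\mathbb D_k)\to\{u(x)\}$.

**Step 4: one bubble.** Suppose that $z_k\in\mathbb D$ and $\liminf_k\gamma_k(z_k)>0$. Put $\lambda_k=\varrho_k(z_k)$.

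We first show that $\lambda_k\to0$. Otherwise, along a subsequence, $e_k$ is uniformly bounded on $B_{\lambda_k}(y'_k,z_k)$. The energy of these balls then tends to zero, because the limit measure is carried by $L$. By (2.3), $\gamma_k(z_k)\to0$, a contradiction. Since $e_k\to0$ locally uniformly off $L$, it also follows that $z_k\to0$.

Let $\tilde v_k=v_k((y'_k,z_k)+\lambda_k\,\cdot)$. Along a subsequence, the $1$-Lipschitz functions $\lambda_k^{-1}r_{v_k}((y'_k,z_k)+\lambda_k\,\cdot)$ converge to a function $\tilde r$ with $\tilde r(0)=1$. The energy measures of $\tilde v_k$ converge to a measure $\tilde\mu$.

By (5.1), the tangential energy of $\tilde v_k$ tends to $0$ locally. So (2.1) shows that $\tilde\mu=dy\otimes\nu$ for a measure $\nu$ on $\mathbb R^2$, and (2.2) shows that $\nu$ is finite. By the two cases of Step 1,
$$\{\tilde r=0\}=\mathbb R^m\times S,$$
where $S$ is the set of atoms of $\nu$. Each atom has mass at least $c\varepsilon_0$, so $S$ is finite.

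Off $\mathbb R^m\times S$, a subsequence of $\tilde v_k$ converges locally uniformly to a map $\omega(z)$ independent of $y$. By Lemma 2.4, $\omega$ is harmonic and has finite energy. It is nonconstant, because (2.3) and $\liminf\gamma_k(z_k)>0$ give $\tilde\mu(\overline B_{3/4})>0$, while $\tilde r>0$ on $\overline B_{3/4}$. By (F5), $\omega$ extends to a harmonic sphere of energy at least $\varepsilon_0(2,X)$.

The energy also converges on our particular slice. For compact $K\subset\mathbb R^2\setminus S$ with null boundary,
$$\int_K\tilde e_k(0,z)\,dz\to\int_K|\nabla\omega|^2. \tag{5.4}$$
Lower semicontinuity gives one inequality. For the other, note that near $\{0\}\times K$ the densities $\tilde e_k$ are uniformly bounded and satisfy $\Delta_{\tilde g_k}\tilde e_k\ge-C_K$, by (F3). For small fixed $s$, the mean value inequality at Lebesgue points gives
$$\tilde e_k(0,z)\le\operatorname*{avg}_{B_s(0,z)}\tilde e_k+C_Ks^2+o(1).$$
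Integrate over $K$. Let $k\to\infty$ using Lemma 2.4, and then let $s\to0$.

**Step 5: all bubbles.** Suppose that Step 4 has produced $\ell\ge0$ bubbles $(\omega_i,S_i,z^i_k,\lambda^i_k)$ satisfying the separation condition (1.1). Put
$$A^i_k(R)=z^i_k+\lambda^i_kK_i(R),\qquad N_k(R)=\mathbb D\setminus\bigcup_iA_k^i(R).$$
For fixed $R$ and large $k$, the set $A^i_k(R)$ lies in $\mathbb D$, and $\varrho_k$ is comparable to $\lambda^i_k$ on it. Hence (1.1) implies that these sets are disjoint for large $k$. By (5.3) and (5.4),
$$\ell\,\varepsilon_0(2,X)\le\sum_iE(\omega_i)\le\theta. \tag{5.5}$$

Consider the condition
$$\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup_{N_k(R)}\gamma_k=0. \tag{5.6}$$
If it fails, then along a subsequence there are $R'_k\to\infty$ and $z_k\in N_k(R'_k)$ with $\liminf\gamma_k(z_k)>0$. Step 4 gives a new bubble, with scale $\lambda_k=\varrho_k(z_k)$.

The new bubble is separated from each earlier one in the sense of (1.1). Otherwise, for some $i$ and along a subsequence, $(z_k-z^i_k)/\lambda_k^i\to z_*$ and $\tilde r_i(0,z_*)=\lim\lambda_k/\lambda^i_k>0$. Then $z_*\notin S_i$, so $z_k\in A^i_k(R)$ for a fixed $R$ and large $k$. This contradicts the choice of $z_k$.

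By (5.5) the process stops after finitely many steps, and then (5.6) holds. Returning to the original coordinates gives assertion 1.

**Step 6: the necks.** By (5.2),
$$\int_{N_k(R)}e_k(y'_k,z)\,dz\le\int_{N_k(R)}\gamma_k^2\varrho_k^{-2}\le C\Big(\sup_{N_k(R)}\gamma_k\Big)^{3/2}.$$
Together with (5.3), (5.4) and (5.6), this proves assertion 2. In particular $\ell\ge1$.

Now apply the covering (4.5) to $F=N_k(R)$, with $p=\frac12$. The image of the $j$-th disc has diameter at most $C\alpha_j$. So, by (5.2),
$$\mathcal H^1_\infty\big(v_k(y'_k,N_k(R))\big)\le C\sum_j\alpha_j\le C\Big(\sup_{N_k(R)}\gamma_k\Big)^{1/2}\sum_j\alpha_j^{1/2}\le C\Big(\sup_{N_k(R)}\gamma_k\Big)^{1/2}.$$
With (5.6), this proves the first statement of assertion 3.

Since $\mathbb D$ is connected and $\ell\ge1$, the closure of each component of $N_k(R)$ meets some $A^i_k(R)$. The image of that component has diameter at most the content just estimated. On the other hand, the image of $A^i_k(R)$ converges to $\omega_i(K_i(R))$ as $k\to\infty$, and these sets converge to $\omega_i(S^2)$ as $R\to\infty$. Hence $u_k(\mathbb D_k)\to\bigcup_i\omega_i(S^2)$ in the Hausdorff distance.

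A Hausdorff limit of compact connected sets is connected. This limit contains $u(x)$, because $u_k(\partial\mathbb D_k)\to\{u(x)\}$. ∎

## References

[A1] W. K. Allard, *On the first variation of a varifold*, Ann. of Math. 95 (1972).

[A2] W. K. Allard, *An integrality theorem and a regularity theorem for surfaces whose first variation with respect to a parametric elliptic integrand is controlled*, Proc. Sympos. Pure Math. 44 (1986).

[Be] F. Bethuel, *On the singular set of stationary harmonic maps*, Manuscripta Math. 78 (1993).

[B+] C. Breiner, A. Fraser, L.-H. Huang, C. Mese, P. Sargent, Y. Zhang, *Regularity of harmonic maps from polyhedra to CAT(1) spaces*, arXiv:1610.07829.

[BL] C. Breiner, S. Lakzian, *Bubble tree convergence for harmonic maps into compact locally CAT(1) spaces*, Calc. Var. Partial Differential Equations 59 (2020), Paper 144; arXiv:1802.08905.

[BH] M. Bridson, A. Haefliger, *Metric Spaces of Non-Positive Curvature*, Springer, 1999.

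[FZ] B. Freidin, Y. Zhang, *A Liouville-type theorem and Bochner formula for harmonic maps into metric spaces*, arXiv:1805.04192.

[H1] *Hessian estimates for stationary harmonic maps*, preprint, arXiv:2612.13666.

[H2] *$W^{2,1}$ estimate for stationary harmonic maps*, preprint, arXiv:2612.14977.

[J] J. Jost, *Two-Dimensional Geometric Variational Problems*, Wiley, 1991.

[KS] N. Korevaar, R. Schoen, *Sobolev spaces and harmonic maps for metric space targets*, Comm. Anal. Geom. 1 (1993).

[L] F.-H. Lin, *Gradient estimates and blow-up analysis for stationary harmonic maps*, Ann. of Math. 149 (1999).

[LR] F.-H. Lin, T. Rivière, *Energy quantization for harmonic maps*, Duke Math. J. 111 (2002).

[MVW] D. Meier, N. Vikman, S. Wenger, *Energy minimizing harmonic 2-spheres in metric spaces*, arXiv:2503.08553.

[NV1] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

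[NV2] A. Naber, D. Valtorta, *Energy identity for stationary harmonic maps*, arXiv:2401.02242.

[P] T. Parker, *Bubble tree convergence for harmonic maps*, J. Differential Geom. 44 (1996).

[Pr] D. Preiss, *Geometry of measures in $\mathbb R^n$: distribution, rectifiability, and densities*, Ann. of Math. 125 (1987).

[R] Yu. G. Reshetnyak, *Inextensible mappings in a space of curvature no greater than $K$*, Siberian Math. J. 9 (1968).

[SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).

[S] R. Schoen, *Analytic aspects of the harmonic map problem*, in Seminar on Nonlinear Partial Differential Equations, MSRI Publ. 2, Springer, 1984.
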